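\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\got}[1]{\mathfrak{#1}}
\newcommand{\KC}{K_{\C}}
\newcommand{\hKC}{\hat{K}_{\C}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}

\begin{document}

\title[Saturation for discrete series]{Saturation for the discrete series of symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be $Sp(2p,\R)$ or $O(p,q)$, with maximal compact subgroup $K$. We prove that the $K$-types of the discrete series of $G$, holomorphic or not, are determined by Kirwan polyhedra up to a factor two: a discrete series with lowest $K$-type $2\Lambda$ contains the $K$-type $2\mu$ if and only if $\mu$ lies in the Kirwan polyhedron attached to $\Lambda$. The factor two cannot be removed in general. The proof uses log canonical centers on a GIT quotient and total positivity in a loop group.
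\end{abstract}

\maketitle

\section*{Introduction}

The orbit method predicts that the $K$-types of a representation are the weights lying in the projection of a coadjoint orbit. General principles give this only after multiplying all weights by an unknown integer, and a saturation theorem says which integer is enough. For tensor products of representations of compact groups, this integer is $1$ for $U(n)$, by Knutson-Tao \cite{KT}, and $2$ for the symplectic and orthogonal groups, by Belkale-Kumar \cite{BK} and Sam \cite{Sam}. Under the root lattice condition, Kapovich-Millson \cite{KM} gave a factor for every type, and the factor $1$ was recently obtained for $Spin(2n)$ in \cite{OAI}.

Much less is known for a noncompact group $G$. The $K$-multiplicities of the discrete series are given by Blattner's formula \cite{HS}, and their semiclassical limit by the formula of Duflo-Heckman-Vergne \cite{DHV}. Both are alternating sums, and neither says which $K$-types occur. Paradan \cite{Par03} expressed these multiplicities as indices on reduced spaces, which gives a necessary condition. For the \emph{holomorphic} discrete series, Deltour \cite{Del} computed the equations of the Kirwan polyhedron, and Paradan \cite{Par20,Par22} studied the Horn cones of $U(p,q)$ and $Sp(2p,\R)$. These works use the fact that a holomorphic discrete series is, as a $K$-module, the tensor product of an irreducible module with a symmetric algebra. This fails for the other discrete series.

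In this paper, we prove the analogue of the theorems of Belkale-Kumar and Sam for every chamber of the discrete series.

\medskip
Let $G$ be $Sp(2p,\R)$, or $O(p,q)$ with $pq$ even and nonzero, and let $\got{g}_{\C}=\got{k}_{\C}\oplus\got{p}$ be the complexified Cartan decomposition. Fix a system $\got{R}^+$ of positive roots for a compact Cartan subalgebra, and let $E\subseteq\got{p}$ be the sum of the positive noncompact root spaces. We view weights as real diagonal matrices, and denote by $\got{t}_+$ the Weyl chamber of $K$. For $\Lambda\in\got{t}_+$, set
\[
\Delta(\Lambda)=\{\mu\in\got{t}_+\ |\ \mu \text{ is $K$-conjugate to } \Lambda+[x,x^*] \text{ for some } x\in E\}.
\]
This is the Kirwan polyhedron of the vector bundle over the flag variety of $K$ with fiber $E$. In the holomorphic case, it is the polyhedron $\Delta_K(K\cdot\Lambda\times E)$ of \cite{Del}. We write $\pi_{\Lambda}$ for the discrete series with positive system $\got{R}^+$ and lowest $K$-type $\Lambda$, when it exists, and $V_\mu$ for the irreducible representation of the identity component $K^\circ$ with highest weight $\mu$. The conventions for the disconnected group $O(p,q)$ are given in section 1.

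\begin{thmIntro}
\label{thmA}
Let $\Lambda,\mu\in\got{t}_+$ be integral weights such that $\pi_{2\Lambda}$ exists. The following assertions are equivalent:
\begin{enumerate}
\item $V_{2\mu}$ occurs in $\pi_{2\Lambda}$,
\item $V_{N\mu}$ occurs in $\pi_{N\Lambda}$ for some $N\geq1$,
\item $\mu\in\Delta(\Lambda)$.
\end{enumerate}
If $\Lambda$ is strictly dominant for $\got{R}^+$, they are also equivalent to
\begin{enumerate}
\item[(4)] $\mu$ lies in the projection of the coadjoint orbit $G\cdot\Lambda$ to $\got{k}^*$.
\end{enumerate}
\end{thmIntro}

The group $G$ is a symmetric subgroup of $\hat G=U(p,q)$, where $q=p$ in the symplectic case. We mark with a hat the objects attached to $\hat G$ and to a positive system compatible with $\got{R}^+$, and we denote by $r$ the restriction of weights from $\hat K$ to $K$. Theorem \ref{thmA} is a consequence of the next statement, in which there is no parity assumption.

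\begin{thmIntro}
\label{thmB}
Let $\hat\Lambda$ and $\hat\mu$ be dominant integral weights of $\hat K$ such that $\pi_{r(\hat\Lambda)}$ exists. If $\hat\mu\in\hat\Delta(\hat\Lambda)$, then $V_{r(\hat\mu)}$ occurs in $\pi_{r(\hat\Lambda)}$.
\end{thmIntro}

These results do not decide the occurrence of every $K$-type. When $\Lambda$ or $\mu$ is not divisible by two, we have only the necessary condition $\mu\in\Delta(\Lambda)$ and the sufficient condition of Theorem \ref{thmB}. For $SO_0(p,q)$, we do not separate weights which are conjugate under $O(p)\times O(q)$. The method does not cover $Sp(p,q)$, $SO^*(2n)$ or the exceptional groups.

The proof borrows several ideas. We stratify a GIT quotient by Bruhat cells, using a variant of Fulton's embedding of matrix Schubert varieties \cite{Ful}, in the spirit of Knutson \cite{Knu} and of the Bruhat atlases of He-Knutson-Lu. We then use Lusztig's description of nilpotent matrices by lattices \cite{Lus81}; see \cite{Shi,FI} for its relation to Kostka-type polynomials. Deducing nonvanishing at a totally positive point from a positive basis is also an idea of Lusztig \cite{Lus94}.

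\medskip
In section 1, we translate the problem into the existence of semi-invariant functions. In section 2, we construct such a function for $\hat G$ at every lattice point of $\hat\Delta(\hat\Lambda)$. Section 3 shows that it can be chosen nonzero at one explicit point, independent of the weights. In section 4, we show that this point comes from $G$, which proves Theorems \ref{thmA} and \ref{thmB}. Section 5 contains examples.

\section{Discrete series and Kirwan polyhedra}

\subsection{Notations}

Let $V=V_0\oplus V_1$ be a $\Z/2$-graded Hermitian space, with $\dim V_0=p\geq1$, $\dim V_1=q\geq1$ and $n=p+q$. Let $\hat K=U(V_0)\times U(V_1)$, and let $\hat{\got{p}}$ be the space of odd endomorphisms of $V$. We consider three cases.
\begin{itemize}
\item[(U)] $G=\hat G=U(p,q)$.
\item[(O)] $G=O(p,q)$ with $pq$ even. Then $V$ carries a nondegenerate symmetric form for which $V_0\perp V_1$.
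\item[(S)] $G=Sp(2p,\R)$. Then $V$ carries a symplectic form for which $V_0$ and $V_1$ are Lagrangian.
\end{itemize}
In cases (O) and (S), $\KC$ is the group of isometries in $\hKC$, and $\got{p}$ is the space of skew-adjoint elements of $\hat{\got{p}}$.

The positive system $\got{R}^+$ is given by a complete flag of graded subspaces $V=F^0\supset F^1\supset\dots\supset F^n=0$, with $(F^l)^\perp=F^{n-l}$ in cases (O) and (S). We have
\[
\hat E=\{x\in\hat{\got{p}}\ |\ xF^l\subseteq F^{l+1}\text{ for all } l\},\qquad E=\hat E\cap\got{p}.
\]
Choose orthonormal bases of $V_0$ and $V_1$ such that each $F^l\cap V_i$ is spanned by the first basis vectors of $V_i$, and such that the bilinear form is antidiagonal with entries $\pm1$ (on each $V_i$ in case (O), on $V_0\times V_1$ in case (S)). Let $T_\C$, $B$ and $B^-$ be the groups of diagonal, upper triangular and lower triangular elements of $\KC^\circ$.

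We identify weights with diagonal matrices in $\got{k}_\C$, using $\tr$ in case (U) and $\frac12\tr$ in the other cases. Integral weights are then the matrices with integer entries. Let $\got{t}_+$ be the set of real diagonal matrices in $\got{k}_\C$ whose entries weakly decrease on each $V_i$. It meets each $K$-orbit of Hermitian elements of $\got{k}_\C$ exactly once. In cases (O) and (S), we have
\begin{equation}
\label{eq:double}
\got{t}_+\subseteq\hat{\got{t}}_+,\qquad\text{and}\qquad r(\mu)=2\mu\ \text{ for all }\mu\in\got{t}_+.
\end{equation}

\subsection{Semi-invariants}

\begin{defn}
A \emph{semi-invariant of weight} $(\Lambda,\mu)$ is a regular function $s$ on $\KC\times E$ such that
\[
s(b'kb,\,b^{-1}xb)=\mu(b')\Lambda(b)\,s(k,x),\quad\text{for all } b'\in B^-,\ b\in B.
\]
It is \emph{extendable} if it is the restriction of a regular function on $\KC\times\got{p}$ with the same property. We denote by $\Gamma$ the set of weights of nonzero semi-invariants.
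\end{defn}

Let $\rho_c$ and $\rho_n$ be the half sums of the positive compact and noncompact roots. If $\Lambda\in\got{t}_+$ is integral and $\Lambda-2\rho_n$ is dominant for $\got{R}^+$, then $G^\circ$ has a discrete series with Harish-Chandra parameter $\Lambda+\rho_c-\rho_n$, whose lowest $K^\circ$-type is $V_\Lambda$. We then say that $\pi_\Lambda$ \emph{exists}, and we define $\pi_\Lambda$ by inducing this representation from $G^\circ$ to $G$. The induction matters only in case (O). Every discrete series of $G$ is a summand of some $\pi_\Lambda$, for a suitable flag, and has the same set of $K^\circ$-types.

\begin{lem}
\label{lem:Ktypes}
The representation $V_\mu$ occurs in $\pi_\Lambda$ if and only if $(\Lambda,\mu)\in\Gamma$.
\end{lem}

\begin{proof}
Let $\mathcal{L}_\Lambda$ be the line bundle on $\KC\times_BE$ whose sections are the functions with $s(kb,b^{-1}xb)=\Lambda(b)s(k,x)$. By Blattner's formula \cite{HS} and the Borel-Weil-Bott theorem, the multiplicity of $V_\mu$ in $\pi_\Lambda$ is the alternating sum of the multiplicities of $V_\mu^*$ in the groups $\mathrm{H}^i(\mathcal{L}_\Lambda)$. The canonical bundle is $\omega=\mathcal{L}_{2\rho_n-2\rho_c}$, so $\mathcal{L}_\Lambda\otimes\omega^{-1}$ is ample relatively to the projective morphism $\KC\times_BE\to\got{p}$. The relative Kodaira vanishing theorem gives $\mathrm{H}^i(\mathcal{L}_\Lambda)=0$ for $i>0$. Finally, the semi-invariants of weight $(\Lambda,\mu)$ are the lowest weight vectors of the copies of $V_\mu^*$ in $\mathrm{H}^0(\mathcal{L}_\Lambda)$.
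\end{proof}

\subsection{The Kirwan polyhedron}

Let $M=\KC/B\times\KC^\circ/B\times\got{p}$, with the diagonal action of $\KC^\circ$, and let
\[
X=\{(gB,hB,x)\in M\ |\ g^{-1}xg\in E\}.
\]
For a character $\chi$ of $B\times B$, we denote by $\mathcal{L}_\chi$ the line bundle on $M$ whose sections are the functions of $(g,h,x)$ of weight $\chi$ under right multiplication. Let $w_0\in K^\circ$ represent the longest element of the Weyl group, and put $\mu^*=-w_0\mu$. The formula $s(w_0h^{-1}g,g^{-1}xg)$ identifies semi-invariants of weight $(\Lambda,\mu)$ with invariant sections of $\mathcal{L}_{\Lambda,\mu^*}$ on $X$. The extendable ones are the restrictions of invariant sections on $M$.

\begin{lem}
\label{lem:moment}
Let $\Lambda,\mu\in\got{t}_+$ be rational. If $(N\Lambda,N\mu)\in\Gamma$ for some $N\geq1$, then $\mu\in\Delta(\Lambda)$. Conversely, if $\mu\in\Delta(\Lambda)$, there is a nonzero extendable semi-invariant of weight $(N\Lambda,N\mu)$ for some $N\geq1$.
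\end{lem}

\begin{proof}
For $g,h\in K$, the moment map of $M$ attached to $\mathcal{L}_{\Lambda,\mu^*}$ takes the value $g\Lambda g^{-1}+h\mu^*h^{-1}+[x,x^*]$ at $(gB,hB,x)$. It has a zero on $X$ if and only if $\mu\in\Delta(\Lambda)$. Let $s$ be a nonzero invariant section of $\mathcal{L}_{N\Lambda,N\mu^*}$ on $X$. It is polynomial in $x$, so $|s|^2e^{-\|x\|^2}$ has a maximum. Differentiating along the orbit of a maximizer, we get a zero of the moment map, after rescaling $x$. Conversely, a zero of the moment map is semistable in $M$, by the Kempf-Ness theorem \cite{KN,Kin}.
\end{proof}

\begin{prop}
\label{prop:orbit}
Let $\Lambda\in\got{t}_+$ be integral and strictly dominant for $\got{R}^+$. A rational point $\mu\in\got{t}_+$ is in $\Delta(\Lambda)$ if and only if it is in the projection of $G\cdot\Lambda$.
\end{prop}

\begin{proof}
We may replace $G$ and $K$ by their identity components, and $\got{t}_+$ by the Weyl chamber of $K^\circ$. The two lemmas above remain true, with the same proofs. Let $\beta_1,\dots,\beta_d$ be the weights of $E$, and let $H_\beta$ be the image of the Lebesgue measure of $\R_{\geq0}$ by $t\mapsto t\beta$. By \cite{DHV}, the projection of the Liouville measure of $G\cdot\Lambda$ is the integral of the Liouville measures of the regular $K$-orbits against the restriction $\beta_\Lambda$, to the open Weyl chamber, of
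\[
\textstyle\sum_{w\in W_K}\varepsilon(w)\,w(\delta_\Lambda*H_{\beta_1}*\dots*H_{\beta_d}).
\]
The projection is proper, so its image meets $\got{t}_+$ in the closure $\Sigma$ of the support of $\beta_\Lambda$.

Let $m_N(\nu)$ be the dimension of the space of semi-invariants of weight $(N\Lambda,\nu)$. For large $N$, it is given by Blattner's formula. Taking Riemann sums, we see that $N^{-d}\sum_\nu m_N(\nu)\delta_{\nu/N}$ converges weakly to $\beta_\Lambda$ on the open chamber. The set $\Delta(\Lambda)$ is closed, because $[x,x^*]\neq0$ for $x\neq0$ nilpotent. Hence $\Sigma\subseteq\Delta(\Lambda)$, by Lemma \ref{lem:moment}.

Conversely, let $\mu\in\Delta(\Lambda)$ and $t\in(0,1)$ be rational. For $N$ sufficiently divisible, multiplication by a semi-invariant gives $m_N(\nu+(1-t)N\mu)\geq m_{tN}(\nu)$. Thus $t\Sigma+(1-t)\mu\subseteq\Sigma$, and we let $t$ tend to $0$.
\end{proof}

\section{Semi-invariants for the unitary group}

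In this section and the next one, we are in case (U) and we omit the hats. We first remove the integer $N$ from Lemma \ref{lem:moment}. It is essential for section 3 that we obtain an extendable function.

\begin{thm}
\label{thm:unitary}
Let $\Lambda,\mu\in\got{t}_+$ be integral, with $\mu\in\Delta(\Lambda)$. There is a nonzero extendable semi-invariant of weight $(\Lambda,\mu)$.
\end{thm}

The tool is the following case of the vanishing theorem for quasi-log varieties.

\begin{thm}[\cite{Amb}, Theorem 4.4; \cite{Fuj}, Theorem 6.3.5]
\label{thm:AF}
Let $(Y,D)$ be a log canonical pair with $K_Y+D\sim0$, and $Z$ a log canonical center. Let $\varphi:Y\to Y'$ be a projective morphism with $\varphi_*\mathcal{O}_Y=\mathcal{O}_{Y'}$, where $Y'$ is projective over an affine variety. For every ample line bundle $\mathcal{A}$ on $Y'$, the restriction $\mathrm{H}^0(Y',\mathcal{A})\to\mathrm{H}^0(\varphi(Z),\mathcal{A})$ is surjective.
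\end{thm}

\subsection{A smooth quotient}
\label{sub:quotient}

Put $\chi=(\Lambda,\mu^*)$. It lies in the hyperplane $\mathcal{H}$ of real characters of $B\times B$ whose $2n$ entries have sum zero. The algebra of invariant sections of all the line bundles $\mathcal{L}_{\chi'}$ on $M$ is finitely generated. So, for each $m\in M$, the weights of the invariant sections which are nonzero at $m$ span a closed rational cone $C(m)\subseteq\mathcal{H}$, and only finitely many cones occur. Let $C$ be the cone of a general point of $X$. By Lemma \ref{lem:moment}, $\chi\in C$.

The cone $C$ spans $\mathcal{H}$. Indeed, write $k=b'u$ on the big cell, with $b'\in B^-$ and $u\in B$ unipotent. The leading principal minors of the two blocks of $k$ are extendable semi-invariants, of weights $(\varpi,\varpi)$. The entry of $uxu^{-1}$ attached to a weight $\beta$ of $E$ has weight $(-\beta,0)$, and it becomes regular after multiplication by such minors. These weights span $\mathcal{H}$, since the weights of $E$ span the traceless diagonal matrices.

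Choose a rational $\chi'$ in the interior of $C$, outside all the cones $C(m)$ which do not span $\mathcal{H}$, and so close to $\chi$ that every $C(m)$ containing $\chi'$ contains $\chi$. Then $\chi'$ is ample, its semistable set $M^{\mathrm{ss}}$ meets $X$, and every point of $M^{\mathrm{ss}}$ is semistable for $\chi$.

The stabilizer in $\KC$ of a point of $M$ is the group of units of an algebra, so it is connected. It is also solvable. If $m$ has a closed orbit in $M^{\mathrm{ss}}$, its stabilizer is reductive, hence a torus, and it consists of scalars because $C(m)$ spans $\mathcal{H}$. It follows that $\KC/\C^*$ acts freely on $M^{\mathrm{ss}}$, with closed orbits. The quotient $Y$ is smooth, and projective over $\got{p}/\!/\KC$. The image $Y_X$ of $X\cap M^{\mathrm{ss}}$ is closed and nonempty. It is projective, because $E$ lies in the null cone of $\got{p}$.

\subsection{An anticanonical divisor}

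Let $\tilde M=\KC\times\KC\times\got{p}$. We view a point $(g,h,x)\in\tilde M$ as the data of two ordered bases $g_i,h_i$ of each $V_i$ and of two maps $x_i:V_i\to V_j$, where $j=1-i$. For $i=0,1$, define two ordered bases of $V$ by concatenation,
\[
\phi_i=(g_i,\,h_j),\qquad \psi_i=\bigl((1+x_i)h_i,\,g_j\bigr),
\]
and let $A_i=\phi_i^{-1}\psi_i\in GL_n(\C)$. Let $\mathbf{B}\supset\mathbf{U}$ be the groups of upper triangular and unitriangular matrices in $GL_n(\C)$. The matrices $A_i$ are $\KC$-invariant, and $B\times B$ preserves their double cosets modulo $\mathbf{B}$. So the pairs of Bruhat cells define a partition of $Y$ into locally closed sets, which we call \emph{strata}.

The map $x_i$ sends the first $a$ vectors of $g_i$ into the span of the first $b$ vectors of $g_j$ if and only if the first $a$ vectors of $\phi_i$ lie in the span of the first $\dim V_i+b$ vectors of $\psi_i$. Therefore \emph{$Y_X$ is a union of strata}.

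\begin{lem}
\label{lem:submersion}
At every point lying over $M^{\mathrm{ss}}$, the differential of the map
\[
\mathbf{U}^4\times\tilde M\longrightarrow GL_n(\C)^2,\qquad (u,g,h,x)\longmapsto(u_1A_0u_2,\ u_3A_1u_4),
\]
has for image the kernel of $d\log(\det A_0\det A_1)$.
\end{lem}

\begin{proof}
We have $\det A_0\det A_1=1$ on $\tilde M$, which gives one inclusion. For the other, we may assume $u=1$. Write a covector as $\sum_i\tr(\eta_i\,\phi_i\,dA_i\,\psi_i^{-1})$, with $\eta_i\in\mathrm{End}(V)$, and suppose that it kills the image. The variations of $u$ show that $\eta_i$ is upper triangular in both bases $\phi_i$ and $\psi_i$. On $\tilde M$, the covector is
\[
\textstyle\sum_i\tr\bigl(\eta_i\,(d\psi_i\,\psi_i^{-1}-d\phi_i\,\phi_i^{-1})\bigr).
\]
Varying $x_i$, we get $\tr(\eta_iy)=0$ for all $y:V_i\to V_j$, that is, $\eta_iV_j\subseteq V_j$. Since $\eta_i$ also preserves $V_i$ and the graph of $x_i$, it is even and commutes with $x_i$. It is then upper triangular in the four bases $g_0,g_1,h_0,h_1$.

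Now vary $g_i$ by $\xi g_i$, with $\xi\in\mathrm{End}(V_i)$. Only $\phi_i$ and $\psi_j$ change, and we get $\tr((\eta_j-\eta_i)\xi)=0$. Thus $\eta_0=\eta_1$, and this element lies in the Lie algebra of the stabilizer of $(gB,hB,x)$. So it is a scalar.
\end{proof}

Let $\delta(A)$ be the product of the lower left minors of sizes $1,\dots,n-1$ of a matrix $A$. Row $a$ occurs in $a-1$ of these minors, and column $a$ in $n-a$ of them. Put $n_i=\dim V_i$. The $a$-th vector of $g_i$ labels row $a$ of $A_i$ and column $n_j+a$ of $A_j$. The $a$-th vector of $h_i$ labels column $a$ of $A_i$ and row $n_j+a$ of $A_j$. Hence $\delta(A_0)\delta(A_1)$ has degree $n_i+1-2a$ in each of these two vectors. It is thus an invariant section of $\mathcal{L}_{2\rho_c,2\rho_c}$. This is the anticanonical bundle of $M$ with its natural linearization, because $\KC$ acts trivially on $\det\got{p}$. Let $D$ be the corresponding divisor on $Y$.

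\begin{cor}
\label{cor:lc}
The pair $(Y,D)$ is log canonical, and $K_Y+D\sim0$. Each nonempty stratum is smooth, with the same codimension as its pair of Bruhat cells. The closures of its components are log canonical centers, or equal to $Y$.
\end{cor}

\begin{proof}
Consider $GL_n(\C)/\mathbf{B}$ with the sum of its Schubert divisors. A Bott-Samelson resolution, with its normal crossings boundary, is a crepant model of this pair \cite[Section 2.2]{Bri}, and every Schubert variety is the image of an intersection of boundary components. So $(GL_n(\C),\mathrm{div}\,\delta)$ is log canonical, and the closures of the nonopen Bruhat cells are log canonical centers. By Lemma \ref{lem:submersion}, the map $\mathbf{B}^4\times\tilde M\to GL_n(\C)^2$ is smooth over $M^{\mathrm{ss}}$. These properties, and the codimensions, are preserved by smooth pullback and by descent along principal bundles.
\end{proof}

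\subsection{A stratum of dimension zero}

\begin{prop}
\label{prop:point}
Let $Z$ be a component of a stratum of smallest dimension contained in $Y_X$. Then $Z$ is a point.
\end{prop}

\begin{proof}
The boundary of $Z$ lies in strata of smaller dimension. So $Z$ is closed in $Y_X$, hence projective. Let $\tilde Z$ be its preimage in $\tilde M$. On $\tilde Z$, we can write $A_i\in\mathbf{U}\sigma_it_i\mathbf{U}$, with $\sigma_i$ a fixed permutation matrix and $t_i$ diagonal. The $2n$ entries of $t_0$ and $t_1$ are $\KC$-invariant invertible functions on $\tilde Z$. By Lemma \ref{lem:submersion}, their logarithmic differentials satisfy exactly one linear relation.

Each entry is attached to a row and a column of some $A_i$. Under $B\times B$, it transforms by the character of the basis vector labelling the column, divided by that of the vector labelling the row. Each of the $2n$ vectors of $g$ and $h$ labels exactly one row and one column. So the entries are the edges of a graph on these vectors, and this graph is a disjoint union of oriented cycles.

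The product of the entries along a cycle descends to $Z$, so it is constant. Distinct cycles give independent relations, hence there is only one cycle. Every integral character in $\mathcal{H}$ is then the weight of a Laurent monomial in the entries. In particular, the ample line bundle on $Y$ defined by a multiple of $\chi'$ is trivial on $Z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unitary}}

Let $R=\bigoplus_{N\geq0}\mathrm{H}^0(M,\mathcal{L}_{N\chi})^{\KC}$. Then $\mathrm{Proj}\,R$ is the GIT quotient of the product of $\got{p}$ with two partial flag varieties, on which $\mathcal{L}_\chi$ is ample. The stabilizers on this product are again connected. At a semistable point, they act on the fiber of $\mathcal{L}_\chi$ by a character of finite order, hence trivially. By Kempf's descent lemma \cite[Th\'eor\`eme 2.3]{DN}, $\mathcal{L}_\chi$ descends to an ample line bundle on $\mathrm{Proj}\,R$.

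By the choice of $\chi'$, we have a projective morphism $Y\to\mathrm{Proj}\,R$. Let $\varphi:Y\to Y'$ be its Stein factorization, and $\mathcal{A}$ the pullback of the above line bundle to $Y'$. By Theorem \ref{thm:AF}, Corollary \ref{cor:lc} and Proposition \ref{prop:point}, some section of $\mathcal{A}$ is nonzero at $\varphi(Z)$. It gives an invariant section of $\mathcal{L}_\chi$ on $M^{\mathrm{ss}}$, which is nonzero at a point of $X$. This section is integral over $R$, since $Y'$ is finite over $\mathrm{Proj}\,R$. As $M$ is normal, it extends to $M$. \qed

\section{Chains of lattices and positivity}

The function given by Theorem \ref{thm:unitary} might vanish on the orthogonal or symplectic locus. We now replace it by a function with a positivity property.

\subsection{Chains}
\label{sub:chains}

Let $z$ be a variable of odd degree, and let $\mathcal{W}$ be the even part of $V[z,z^{-1}]$. Let $w_1,\dots,w_p$ be the basis of $V_0$ in reverse order, let $w_{p+1},\dots,w_n$ be the basis of $zV_1$ in reverse order, and put $w_{j+n}=z^2w_j$. Then $(w_j)_{j\in\Z}$ is a basis of $\mathcal{W}$. Denote by $W_j$ the span of the $w_i$ with $i>j$. For $0\leq l\leq n$, set
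\[
a_l=p-\dim(F^l\cap V_0),\qquad b_l=n-\dim(F^l\cap V_1).
\]
Thus $(a_0,b_0)=(0,p)$ and $(a_n,b_n)=(p,n)$.

\begin{defn}
A \emph{chain} is a sequence $(P_l,Q_l)_{0\leq l\leq n}$ of subspaces of $W_0$, of codimensions $a_l$ and $b_l$, such that $(P_0,Q_0)=(W_0,W_p)$ and
\[
Q_l\subseteq P_{l+1}\subseteq P_l,\qquad z^2P_l\subseteq Q_{l+1}\subseteq Q_l.
\]
It is \emph{transverse} if $P_0=V_0\oplus P_n$ and $Q_0=zV_1\oplus Q_n$.
\end{defn}

The chains form a tower of projective bundles, in which the transverse ones are open. A chain is the same thing as a decreasing sequence of graded subspaces $L_l=P_l\oplus z^{-1}Q_l$ of $V[z]$, with $zL_l\subseteq L_{l+1}$ and the given codimensions. If it is transverse, then $V[z]/L_n\cong V$. Multiplication by $z$ gives an odd endomorphism $x$ of $V$, and the spaces $\Phi^l=L_l/L_n$ form a graded flag with $x\Phi^l\subseteq\Phi^{l+1}$. Conversely, $L_l=\Phi^l\oplus(z-x)V[z]$. So \emph{the variety of transverse chains is $\KC\times_BE$}. Under the identifications
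\begin{equation}
\label{eq:ident}
V_0\cong P_0/P_n,\qquad V_1\cong Q_0/Q_n,
\end{equation}
the map $x:V_1\to V_0$ is induced by the inclusion, and $x:V_0\to V_1$ by $z^2$.

For $i\in\Z/n$, let $f_i$ be the endomorphism of $\mathcal{W}$ which sends $w_{j+1}$ to $w_j$ if $j\equiv i$, and to $0$ otherwise. Let $I_l$ be the complement of $\{a_l,b_l\}$ in $\Z/n$, and let $N_l$ be the unipotent group whose Lie algebra is generated by the $f_i$ with $i\in I_l$. Notice that $N_0$ is the unipotent radical of $B^-$. To $u=(u_0,\dots,u_n)\in\prod_lN_l$, we attach the chain
\begin{equation}
\label{eq:chain}
P_l=u_0\cdots u_lW_{a_l},\qquad Q_l=u_0\cdots u_lW_{b_l}.
\end{equation}
The group $N_l$ preserves $W_{a_l}$ and $W_{b_l}$. On each of $W_{a_l}/W_{b_l}$ and $W_{b_l}/W_{a_l+n}$, it acts as the maximal unipotent group opposite to the flag $(W_j)$. So \eqref{eq:chain} is a chain, and these chains are dense. They are all transverse, since $u_0\cdots u_n$ preserves the span of the $w_i$ with $i\leq j$, for every $j$.

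\begin{defn}
The \emph{positive point} of $\KC\times_BE$ is the chain \eqref{eq:chain} attached to the elements $u_l^+=\exp\bigl(\sum_{i\in I_l}f_i\bigr)$.
\end{defn}

\begin{thm}
\label{thm:positive}
Let $\Lambda,\mu\in\got{t}_+$ be integral, with $\mu\in\Delta(\Lambda)$. There is a semi-invariant of weight $(\Lambda,\mu)$ which does not vanish at the positive point.
\end{thm}

\subsection{A positive basis}

Consider a symmetric Kac-Moody algebra with Chevalley generators $e_i,f_i$, and a tensor product $\mathbb{T}$ of irreducible integrable modules with highest weight vectors $v_1,\dots,v_s$. A \emph{monomial} of $\mathbb{T}$ is a vector
\[
m_1\bigl(v_1\otimes m_2(v_2\otimes\cdots\otimes m_sv_s)\bigr),
\]
where the $m_j$ are possibly empty words in the $f_i$.

\begin{thm}[Webster \cite{Web}, Chuang-Rouquier \cite{CR}]
\label{thm:basis}
The space $\mathbb{T}$ has a basis $\mathbb{B}$ of weight vectors such that
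\begin{enumerate}
\item every monomial has nonnegative coordinates in $\mathbb{B}$,
\item for every $i$, the subspace $f_i\mathbb{T}$ is spanned by a subset of $\mathbb{B}$.
\end{enumerate}
\end{thm}

Indeed, \cite[Chapter 4]{Web} identifies $\mathbb{T}$, with its factors in reverse order, with the complexified Grothendieck group of projective modules over a tensor product algebra. The monomials are classes of projective modules, and $\mathbb{B}$ consists of the classes of the indecomposable ones. The dual basis is given by the simple modules. Assertion (2) says that the kernel of the transpose of $f_i$ is spanned by simple modules, which follows from \cite[Proposition 5.20]{CR}. See also \cite{Zhe} for a geometric construction.

\subsection{Proof of Theorem \ref{thm:positive}}

The algebra $\widehat{\got{sl}}_n$ acts on the semi-infinite wedge space of $\mathcal{W}$, with the $f_i$ above as lowering operators. The vector $|j\rangle=w_{j+1}\wedge w_{j+2}\wedge\cdots$ is a highest weight vector, and it generates an irreducible integrable module $\mathcal{V}_j$ \cite[Lecture 9]{KR}.

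Let $(k,x)\in\KC\times E$, and let $(P_l,Q_l)$ be the chain of the pair $(kF,kxk^{-1})$. Let $\xi_n$ and $\eta_n$ be the wedge vectors of $P_n$ and $Q_n$, normalized to have coefficient $1$ on $|p\rangle$ and $|n\rangle$ respectively. Let $\xi_l$ be the wedge product of the first $p-a_l$ columns of $k|_{V_0}$ with $\xi_n$. Let $\eta_l$ be the wedge product of the first $n-b_l$ columns of $k|_{V_1}$, each multiplied by $z$, with $\eta_n$. These are wedge vectors of $P_l$ and $Q_l$, and they are regular functions of $(k,x)$.

Multiplying semi-invariants by a power of $\det k$, we may assume that $\Lambda$ has nonnegative entries. We can then choose integers $c_l,d_l\geq0$, for $l<n$, such that
\[
\Omega(k,x)=\bigotimes_{l=0}^n\xi_l^{\otimes c_l}\otimes\eta_l^{\otimes d_l}
\quad\text{satisfies}\quad
\Omega(kb,b^{-1}xb)=\Lambda(b)\,\Omega(k,x)\ \text{ for } b\in B.
\]
Here $c_n=d_n=N$ is a large integer. Put $v_l=|a_l\rangle^{\otimes c_l}\otimes|b_l\rangle^{\otimes d_l}$. At a chain \eqref{eq:chain}, the vector $\Omega$ is a nonzero multiple of
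\[
\Omega_u=u_0\bigl(v_0\otimes u_1(v_1\otimes\cdots\otimes u_nv_n)\bigr).
\]
By density, $\Omega$ takes its values in $\mathbb{T}=\bigotimes_l\mathcal{V}_{a_l}^{\otimes c_l}\otimes\mathcal{V}_{b_l}^{\otimes d_l}$. We lift the action of $\KC$ on $\mathcal{W}$ to the wedge space so that it fixes $|p\rangle$ for the factors $\xi_l$, and $|n\rangle$ for the factors $\eta_l$. Then $\mathbb{T}$ is a rational $\KC$-module, and $\Omega(k,x)=k\,\Omega(1,x)$.

Up to signs, the coordinates of $\xi_n$ and $\eta_n$ include $1$ and all the entries of $kxk^{-1}$. Those of $\xi_l$ and $\eta_l$ include the Pl\"ucker coordinates of the columns of $k$ which define them. Now let $s$ be the function of Theorem \ref{thm:unitary}. Since it is extendable, it is a polynomial in the entries of $kxk^{-1}$ and in these Pl\"ucker coordinates, homogeneous of degrees $c_l,d_l$ in the latter. So, for $N$ large, $s=\ell\circ\Omega$ for a linear form $\ell$ on $\mathbb{T}$. By complete reducibility, we may assume that $\ell(b'v)=\mu(b')\ell(v)$ for $b'\in B^-$. This means that $\ell$ is supported on the weight $\mu$ of $T_\C$, and kills $f_i\mathbb{T}$ for $i\in I_0$.

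Let $\mathcal{M}$ be the family of monomials $m_0(v_0\otimes m_1(v_1\otimes\cdots\otimes m_nv_n))$ in which $m_l$ is a word in the $f_i$ with $i\in I_l$. Every $\Omega_u$ is a linear combination of these. Since $s\neq0$, there is $m\in\mathcal{M}$ with $\ell(m)\neq0$. So some $\mathbf{b}\in\mathbb{B}$ occurring in $m$ has $\ell(\mathbf{b})\neq0$. Then $\mathbf{b}$ has weight $\mu$, and lies in no $f_i\mathbb{T}$ with $i\in I_0$. By Theorem \ref{thm:basis} (2), the coordinate form $\mathbf{b}^*$ kills these subspaces. Hence $\mathbf{b}^*\circ\Omega$ is a semi-invariant of weight $(\Lambda,\mu)$.

Finally, expanding the exponentials shows that $\Omega_{u^+}$ is a finite linear combination of \emph{all} the nonzero members of $\mathcal{M}$, with positive coefficients. By Theorem \ref{thm:basis} (1), we have $\mathbf{b}^*(\Omega_{u^+})>0$. \qed

\section{Proof of the main theorems}

We return to cases (O) and (S), and we restore the hats.

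\subsection{The positive point is self-dual}

Let $(\Phi,x)$ be the positive point of $\hKC\times_{\hat B}\hat E$, and let $F^-$ be the pair of flags of $V_0$ and $V_1$ fixed by $\hat B^-$.

\begin{prop}
\label{prop:selfdual}
There is a nondegenerate bilinear form on $V$, of the same type \emph{(O)} or \emph{(S)} as the given one, for which $x$ is skew-adjoint and the flags $\Phi$ and $F^-$ are self-dual.
\end{prop}

\begin{proof}
Put $c=p$ in case (O), and $c=n$ in case (S). The equalities $(F^l)^\perp=F^{n-l}$ give
\begin{align*}
\text{(O)}&\qquad a_{n-l}=c-a_l,\quad b_{n-l}=c-b_l+n,\\
\text{(S)}&\qquad a_{n-l}=c-b_l,\quad b_{n-l}=c-a_l.
\end{align*}
Define a symmetric form on $\mathcal{W}$ by $\langle w_i,w_j\rangle=1$ if $i+j=c+1$, and $0$ otherwise. The orthogonal of $W_j$ is $W_{c-j}$, the operator $z^2$ is self-adjoint, and the adjoint of $f_i$ is $f_{c-i}$. Since $c-I_l=I_{n-l}$, the adjoint of $u_l^+$ is $u_{n-l}^+$.

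Put $\gamma_l=u_0^+\cdots u_l^+$ and $\gamma_{-1}=1$. Then $\gamma_n$ is self-adjoint, so the form
\[
\beta(v,w)=\langle\gamma_n^{-1}v,w\rangle
\]
is symmetric, and $z^2$ is self-adjoint for $\beta$. The $\beta$-orthogonal of $\gamma_lW_j$ is $\gamma_{n-l-1}W_{c-j}$. Recall that the last factor $u_l$ may be omitted in \eqref{eq:chain}. We obtain
\begin{align*}
\text{(O)}&\qquad P_l^\perp=P_{n-l},\quad Q_l^\perp=z^{-2}Q_{n-l},\\
\text{(S)}&\qquad P_l^\perp=Q_{n-l},\quad Q_l^\perp=P_{n-l}.
\end{align*}

We now use the identifications \eqref{eq:ident}. In case (O), the forms $\beta$ and $\beta(z^{-2}\cdot,\cdot)$ induce nondegenerate symmetric forms $\beta_0$ on $V_0$ and $\beta_1$ on $V_1$. For $v\in P_0$ and $w\in Q_0$, we have
\[
\beta_0(v,xw)=\beta(v,w)=\beta_1(xv,w).
\]
So $x$ is skew-adjoint for $\beta_0\oplus(-\beta_1)$.

In case (S), $\beta$ induces a perfect pairing between $V_0$ and $V_1$, hence a symplectic form $\omega$ on $V$. The form $\omega(x\cdot,\cdot)$ is $\beta$ on $V_1$, it is $-\beta(z^2\cdot,\cdot)$ on $V_0$, and it vanishes between $V_0$ and $V_1$. It is symmetric, so $x$ is skew-adjoint.

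In both cases, the formulas for $P_l^\perp$ and $Q_l^\perp$ say that $\Phi$ is self-dual. The members of $F^-$ are spanned by $w_1,\dots,w_a$ or by $w_{p+1},\dots,w_{p+a}$. Since $\gamma_n^{-1}w_i$ is a combination of the $w_j$ with $j\leq i$, we have $\beta(w_i,w_j)=0$ when $i+j\leq c$. This says that $F^-$ is self-dual.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Let $s$ be the semi-invariant of weight $(\hat\Lambda,\hat\mu)$ on $\hKC\times\hat E$ given by Theorem \ref{thm:positive}. As an invariant section on $\hat X$, it does not vanish at $(\Phi,F^-,x)$. Two forms of the same type (O) or (S) are conjugate under $\hKC$. Moreover, by Witt's theorem, $\KC$ acts transitively on the self-dual pairs of complete flags of $V_0$ and $V_1$. This is where we need the full orthogonal groups. By Proposition \ref{prop:selfdual}, the triple $(\Phi,F^-,x)$ is therefore $\hKC$-conjugate to a triple $(kF,F^-,kyk^{-1})$ with $k\in\KC$ and $y\in E$. Thus $s(k,y)\neq0$.

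The restriction of $s$ to $\KC\times E$ is then a nonzero semi-invariant of weight $(r(\hat\Lambda),r(\hat\mu))$, and we conclude by Lemma \ref{lem:Ktypes}. \qed

\subsection{Proof of Theorem \ref{thmA}}

Clearly (1) implies (2), and (2) implies (3) by Lemmas \ref{lem:Ktypes} and \ref{lem:moment}. Assume (3). Since $E\subseteq\hat E$ and $K\subseteq\hat K$, we have $\mu\in\hat\Delta(\Lambda)$. By \eqref{eq:double}, Theorem \ref{thmB} applied to $\hat\Lambda=\Lambda$ and $\hat\mu=\mu$ gives (1). The equivalence with (4) is Proposition \ref{prop:orbit}. \qed

\section{Examples}

We take $G=Sp(2p,\R)$ with $p\geq2$. Then $K=U(p)$, and weights are written $\mu=(\mu_1\geq\dots\geq\mu_p)$ in the usual basis $(\varepsilon_1,\dots,\varepsilon_p)$.

\subsection{The holomorphic chamber}

Here $E=\mathrm{Sym}^2(\C^p)$. Deltour \cite{Del} showed that $\Delta(\Lambda)$ is defined in $\got{t}_+$ by the inequalities $\mu_i\geq\Lambda_i$. Take $\Lambda=(a,\dots,a)$ with $a>p$. The $K$-types of $\pi_\Lambda$ are the $\Lambda+\nu$, where $\nu$ is a partition with even parts. The weight $\Lambda+\varepsilon_1+\varepsilon_2$ lies in $\Delta(\Lambda)$ and differs from $\Lambda$ by a root, but it is not a $K$-type. So the factor two in Theorem \ref{thmA} is necessary, even under the root lattice condition.

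\subsection{The generic chamber}

At the other extreme, suppose that the parities of the quotients $F^l/F^{l+1}$ alternate. The simple roots are then
\[
\varepsilon_1+\varepsilon_p,\quad -\varepsilon_p-\varepsilon_2,\quad \varepsilon_2+\varepsilon_{p-1},\quad\dots
\]
(or their images by $-w_0$), and all of them are noncompact. These are the discrete series which have a Whittaker model.

Let $x=\sum_\alpha c_\alpha x_\alpha$ be a combination of simple root vectors. Then $[x,x^*]=\sum_\alpha|c_\alpha|^2[x_\alpha,x_\alpha^*]$. So $\Delta(\Lambda)$ contains every $\mu\in\got{t}_+$ such that $\mu-\Lambda$ is in the cone spanned by $\got{R}^+$. Conversely, if $(\Lambda,\mu)\in\Gamma$, restricting a semi-invariant to $k=1$ shows that $\mu-\Lambda$ is a sum of weights of $E$. Theorem \ref{thmA} then takes the following form.

\begin{cor}
Let $\Lambda$ and $\mu$ be dominant integral weights of $U(p)$, and put $\nu=\mu-\Lambda$. Assume that $\pi_{2\Lambda}$ exists for the simple roots displayed above. Then $V_{2\mu}$ occurs in $\pi_{2\Lambda}$ if and only if the $p$ partial sums
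\[
\nu_1,\quad \nu_1-\nu_p,\quad \nu_1-\nu_p+\nu_2,\quad \nu_1-\nu_p+\nu_2-\nu_{p-1},\quad\dots
\]
are nonnegative.
\end{cor}

\end{document}
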